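\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ori}{\mathrm{or}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
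\DeclareMathOperator{\St}{St}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cl}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A spectral decomposition of orbital integrals]{A spectral decomposition of orbital integrals for reductive groups over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of any characteristic. We write the orbital integral of a regular elliptic element $\gamma$ as an integral of tempered characters and compute the density. It is a finite alternating sum of traces, taken over the facets of the building which are stable under $\gamma$. This proves a conjecture of Kazhdan and extends his formula for $\PGL(2)$ to all $G$. The result follows from an identity in the cocenter of the Hecke algebra, which extends Euler--Poincar\'e functions to the continuous spectrum. The same identity gives the spectral measure of every invariant distribution supported on compact elements, in particular the Plancherel measure.
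\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of arbitrary characteristic and $G$ the group of $F$-points of a connected reductive $F$-group. We write $\cH$ for the algebra of locally constant compactly supported measures on $G$ and put $\cH_G=\cH/[\cH,\cH]$. By an \emph{invariant distribution} we mean a linear form on $\cH_G$. Examples are the characters $\chi_\pi(f)=\tr\pi(f)$ and the orbital integrals $I_\gamma$ of regular elliptic elements $\gamma$. Let $\hat G_t$ be the tempered dual. A \emph{measure} on $\hat G_t$ is a complex Borel measure of finite variation on each Bernstein component. Kazhdan \cite{K} proposed the following.

\begin{conj}\label{conj}
If $\gamma\in G$ is regular elliptic, then $I_\gamma=\int\chi_\pi\,dm_\gamma(\pi)$ for exactly one measure $m_\gamma$ on $\hat G_t$.
\end{conj}

He computed $m_\gamma$ for $\PGL(2,F)$. For general $G$ he asked for an expression, through traces of induced representations, of the part of $I_\gamma$ which is not accounted for by elliptic characters \cite[\S10]{K}. The group $\SL(2,F)$ in odd residual characteristic had been treated by Sally and Shalika \cite{SaSh}. See \cite{HS} for the history of the problem and for its solution over $\R$.

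For $F$ of characteristic zero, Arthur \cite[\S4]{A2} deduced the existence of $m_\gamma$ from the local trace formula. He identified its density with a value of the function which represents an invariant weighted character. The discrete part of $m_\gamma$ consists of character values, and for these Schneider and Stuhler \cite[III.4]{ScSt} gave a fixed point formula on the building. We prove a fixed point formula for the whole of $m_\gamma$, for all $G$ and all $F$.

Fix a minimal Levi subgroup $M_0$ and let $\cL$ be the set of Levi subgroups containing it. For $M\in\cL$ let $W^M$ be its Weyl group, $A_M$ its split center and $\cP(M)$ the set of parabolic subgroups with Levi factor $M$. Define $H_M:M\to\fa_M=\Hom(X^*(M)_F,\R)$ by $\la\xi,H_M(m)\ra=-\val\xi(m)$, and let $M^0$ and $\Lambda_M$ be its kernel and image. As usual $\fa_M=\fa_M^G\oplus\fa_G$. Let $X(M)=\Hom(\Lambda_M,\C^\times)$ be the group of unramified characters and $X_u(M)$ its unitary part. We put $G^\mu=H_G^{-1}(\mu)$ and denote by $G^\mu_c\subset G^\mu$ the subset of elements which are compact modulo the center.

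The spectrum is parametrized by the spaces $R_{st}(M)$ of \emph{supertempered} virtual representations. The space $R_{st}(M)$ is spanned by the square-integrable representations and certain combinations of other tempered ones. It carries a non-degenerate pairing. The symbol $\int_M\Phi(\tau,\tau^*)\,d\tau$ means that we sum over dual bases and integrate over unitary unramified twists, see \eqref{int}. For square-integrable $\tau$ the dual $\tau^*$ is the contragredient.

Now fix $M\in\cL$, $P\in\cP(M)$ and an irreducible representation $\tau$ of $M$. Put
\[
\fa=\fa_M^G,\qquad r=\dim\fa,\qquad \Lambda=\Lambda_M\cap\fa .
\]
For $s\in\fa^*_\C$ let $\tau_s=\tau\otimes e^{\la s,H_M\ra}$ and $V_s=i_P(\tau_s)$. Induction is normalized, and $G$ acts by right translations. For generic $s$ we identify $V_s$ with each $i_Q(\tau_s)$, $Q\in\cP(M)$, by the standard intertwining operator $J_{Q|P}$.

Every maximal proper parabolic subgroup $R\supset M$ has a fundamental weight $\xi_R\in\fa^*$. Consider the polytopes $\{\lambda\in\fa:\la\xi_R,\lambda\ra\le h_R\text{ for all }R\}$ whose normal fan is the fan of chambers in $\fa^*$. Their volume, normalized so that $\Lambda$ has covolume $1$, is a homogeneous polynomial $\Vol(h)$ of degree $r$. In each of its monomials the groups $R$ which occur contain a common $Q\in\cP(M)$.

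Let $\cB$ be the reduced building of $G$ and $o$ a special vertex in the apartment of $M_0$. The Busemann function $b_R$ on $\cB$ is determined by the conditions $b_R(o+\lambda)=\la\xi_R,\lambda\ra$ on this apartment and $b_R(umx)=\la\xi_R,H_L(m)\ra+b_R(x)$ for $m$ in the Levi factor $L$ and $u$ in the unipotent radical of $R$. For a facet $\kappa$ we put
\[
b_R(\kappa)=\min_{x\in\bar\kappa}b_R(x).
\]
Let $G_\kappa$ be the stabilizer of $\kappa$, let $\epsilon_\kappa$ be its orientation character, and let $U_\kappa=U^{(n)}_\kappa$ be the congruence subgroup of level $n$ of \cite[I.2]{ScSt}. We choose $n$ so that every representation in the Bernstein component of $V_s$ is spanned by its $U_x$-fixed vectors, where $x$ runs through the vertices. Every large $n$ has this property.

For a meromorphic family $\varphi(s)\in V_s^{U_\kappa}$, viewed in $i_Q(\tau_s)$ for some $Q\subset R$, define
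\[
(\nabla_R\varphi)(s,g)=\bigl(\partial_{\xi_R}-b_R(g\kappa)\bigr)\varphi(s,g),
\]
where $\partial_\xi$ is the derivative in $s$ along $\xi$. We shall see that $\nabla_R$ does not depend on $Q$ and that the differential operator
\[
\cM_\kappa=\Vol\bigl((\nabla_R)_R\bigr)
\]
has order zero. So it is a meromorphic family of $G_\kappa$-endomorphisms $\cM_\kappa(s)$ of the finite-dimensional spaces $V_s^{U_\kappa}$. Formula \eqref{flag} writes it as a sum of products of $r$ logarithmic derivatives of intertwining operators.

Let $d_\kappa g$ be the Haar measure on $G_\kappa$ for which $G_\kappa\cap G^0$ has volume $1$. For $\mu\in\Lambda_G$ we define an element of $\cH$ by
\begin{equation}\label{E}
E^\mu_\tau(s)=(-1)^r\sum_{\kappa\bmod G^0}(-1)^{\dim\kappa}\,\epsilon_\kappa(g)\,
\tr\bigl(g\,\cM_\kappa(s)\mid V_s^{U_\kappa}\bigr)\,1_{G_\kappa\cap G^\mu}(g)\,d_\kappa g ,
\end{equation}
and extend the definition linearly to virtual $\tau$. For $M=G$ we have $\cM_\kappa=1$, and \eqref{E} is the Euler--Poincar\'e function of \cite{ScSt}.

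\begin{thm}\label{main}
Let $\mu\in\Lambda_G$.

$a)$ For $\tau\in R_{st}(M)$ the image of $E_\tau^\mu(s)$ in $\cH_G$ is holomorphic at $s=0$. Its value $E^\mu_\tau\in\cH_G$ does not depend on the choices made. The map $\chi\mapsto E^\mu_{\tau\chi}$ is a rational function on $X(M)$ without poles on $X_u(M)$.

$b)$ For every $f\in\cH$ we have the following equality in $\cH_G$:
\[
1_{G_c^\mu}\,f=\sum_{M\in\cL}\frac{|W^M|}{|W^G|}\int_M\chi_{i_M\tau^*}(f)\;E^\mu_\tau\,d\tau .
\]
\end{thm}

Thus an invariant distribution $D$ supported on $G^\mu_c$ has the spectral density $\tau\mapsto D(E^\mu_\tau)$. To apply this to $I_\gamma$ we normalize it by
\[
I_\gamma(f\,dg)=\frac1{[G:A_GG^0]}\sum_{x\in G/A_GG^0}\int_{G^0}f(gx\gamma x^{-1}g^{-1})\,dg .
\]
For semisimple $G$ this is the functional of \cite{K}.

\begin{thm}\label{orb}
Let $\gamma\in G$ be regular elliptic. Then
\[
I_\gamma=\sum_{M\in\cL}\frac{|W^M|}{|W^G|}\int_M L_\gamma(\tau)\,\chi_{i_M\tau^*}\,d\tau ,
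\]
where $L_\gamma(\tau)$ is the value at $s=0$ of the finite sum
\[
(-1)^r\sum_{\kappa:\ \gamma\kappa=\kappa}(-1)^{\dim\kappa}\,\epsilon_\kappa(\gamma)\,
\tr\bigl(\gamma\,\cM_\kappa(s)\mid V_s^{U_\kappa}\bigr),
\]
extended linearly in $\tau$.
\end{thm}

The level $n$ depends only on the Bernstein component and not on $\gamma$. So $\gamma$ enters only through its stable facets and its images in the groups $G_\kappa/U_\kappa$.

\begin{cor}\label{meas}
Let $D$ be an invariant distribution supported on the closure of the set of conjugates of a compact set. Then $D=\int\chi_\pi\,dm(\pi)$ for a unique measure $m$ on $\hat G_t$. In particular Conjecture \ref{conj} is true.
\end{cor}

Theorem \ref{main} applies equally to unipotent and other singular orbital integrals, whenever they converge. For the distribution $f\,dg\mapsto f(1)$ it shows that the Plancherel density is
\begin{equation}\label{pl}
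(-1)^r\sum_{\kappa\bmod G^0}(-1)^{\dim\kappa}\,\frac{\tr\cM_\kappa(s)}{\vol(G_\kappa\cap G^0,dg)} .
\end{equation}
This extends the formula of \cite{ScSt} for formal degrees.

We prove Theorem \ref{main} by taking traces in an irreducible representation $\pi$. In Sections 2 and 3 we find the spectral density of $f\mapsto\chi_\pi(1_{G^\mu_c}f)$ in terms of the Jacquet modules of $\pi$. The main work is to show that $\chi_\pi(E^\mu_\tau(s))$ is the same rational function. For this we prove an index formula in Sections 4 and 5, and verify its hypotheses on horoballs of the building in Section 6. No trace formula and no integrability of characters is used. The last section treats $\PGL(2,F)$ as an example.

Several ideas come from earlier work. The operators $\cM_\kappa$ are variants, attached to facets, of the operators which define Arthur's weighted characters. Formula \eqref{flag} is of the kind found for the latter by Finis and Lapid \cite{FL}. The local computation in Section 5 is a form of the residue formula for the Chern character of a complex \cite{AL}. A compactification of the Bernstein variety was used to study characters by Bezrukavnikov and Kazhdan \cite{BK}.

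\section{Elliptic representations and compact elements}

This section collects known facts, in a form valid in every characteristic.

Let $R(M)$ be the complexified Grothendieck group of representations of $M$ of finite length, and $R_{ind}(M)$ the span of the properly induced ones. We write $r_P$ for the normalized Jacquet functor, and $i_M$ for the map $R(M)\to R(G)$ given by any $i_P$. For $\tau,\pi$ of finite length the smooth homology groups $H_j(M^0,\tau\otimes\pi)$ are finite-dimensional representations of $\Lambda_M$. Let $[\tau,\pi]$ be the alternating sum of the dimensions of their unipotent parts. For irreducible $\tau,\pi$ this number vanishes unless $\tau$ and $\pi^\vee$ have the same infinitesimal character. In that case it is the Euler--Poincar\'e pairing of $\tau$ and $\pi^\vee$ in the category with fixed central character.

\begin{cl}\label{known}
$a)$ The radical of the form $[\ ,\ ]$ on $R(M)$ is $R_{ind}(M)$.

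$b)$ An element of $\cH_G$ on which all irreducible characters vanish is zero.
\end{cl}

The vanishing on $R_{ind}(M)$ is \cite[III.4.18]{ScSt}. By \cite[Theorems 2--4]{OS} the form is given on tempered representations by Arthur's $R$-group formula, in any characteristic. The radical of that formula is spanned by induced representations \cite[\S\S2--3]{A1}. Part $b)$ is Kazhdan's density theorem \cite{K0}; see \cite{Fl,HL} for arbitrary characteristic.

Let $P=LN$ and let $\pi$ be tempered. The weak constant term $r_P^w\pi$ is the summand of $r_P\pi$ on which $A_L$ has unitary exponents. By \cite[III.2, III.3]{W}, the functors $i_P$ and $r_P^w$ preserve temperedness, are transitive, and satisfy the geometric lemma.

The class $r_L^w\pi$ of $r_P^w\pi$ depends only on $L$. For opposite parabolic subgroups this follows from Casselman's duality, because irreducible tempered representations are unitary. The case of adjacent ones follows by transitivity. A virtual tempered representation is \emph{supertempered} if $r_L^w\pi=0$ for all $L\ne G$; compare \cite{He}. These form the space $R_{st}(G)$.

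Let $\fa_P^+\subset\fa_L^G$ be the open cone on which the roots of $A_L$ in $N$ are positive, so that $\fa_G^+=\{0\}$.

\begin{lem}\label{st}
$a)$ $R(G)=R_{ind}(G)\oplus\bigoplus_\chi R_{st}(G)\chi$, where $\chi$ runs through the positive unramified characters.

$b)$ Let $\pi\in R_{st}(G)$, and let an irreducible $\pi'$ occur in $r_P\pi$ with non-zero coefficient. Then the linear form on $\fa_L^G$ given by $\log|\omega_{\pi'}|$, where $\omega_{\pi'}$ is the central character, is negative on $-\overline{\fa_P^+}\setminus\{0\}$.
\end{lem}

\begin{proof}
$a)$ Let $W(M)=N_G(M)/M$ and $\tau\in R_{st}(M)^{W(M)}$. By the geometric lemma $r_L^wi_M\tau=0$ unless $L$ contains a conjugate of $M$, and $r_M^wi_M\tau=|W(M)|\tau$. Given a virtual tempered $\pi$, take $M$ minimal with $r_M^w\pi\neq0$, subtract $|W(M)|^{-1}i_Mr_M^w\pi$, and repeat. This shows that the virtual tempered representations are the sum of the spaces $i_MR_{st}(M)^{W(M)}$ over conjugacy classes of $M$. Applying $r^w_M$ for a minimal $M$ occurring in a relation shows that the sum is direct. Now use the fact that standard modules form a basis of $R(G)$.

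$b)$ By temperedness the form is non-positive on this cone. Suppose that it vanishes on the edge which corresponds to a maximal $R\supset P$. Then the coefficient of $\pi'$ in $r_P\pi$ equals its coefficient in the Jacquet module of $r_R^w\pi=0$, a contradiction.
\end{proof}

The space $R_{st}(M)$ is the direct sum of finite-dimensional spaces $R_{st}(M)_\theta$ indexed by infinitesimal characters. In each Bernstein component the $\theta$ which occur form finitely many $X_u(M)$-orbits \cite{BDK,HL}, with finite stabilizers $X_\theta$. By Claim \ref{known} and Lemma \ref{st}, a basis $\tau_{\theta,j}$ of $R_{st}(M)_\theta$ has a dual basis $\tau^*_{\theta,j}$ in $R_{st}(M)_{\theta^\vee}$. For a bilinear expression $\Phi$ we put
\begin{equation}\label{int}
\int_M\Phi(\tau,\tau^*)\,d\tau=\sum_{\theta\bmod X_u(M)}\frac1{|X_\theta|}\sum_j\int_{X_u(M)}\Phi(\tau_{\theta,j}\chi,\tau^*_{\theta,j}\chi^{-1})\,d\chi ,
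\end{equation}
where $d\chi$ is the Haar measure of mass $1$. In our formulas only finitely many terms are non-zero for a given $f\in\cH$.

We denote by $f^P$ the normalized constant term, so that $\chi_{i_P\pi'}(f)=\chi_{\pi'}(f^P)$. The next lemma is due to Deligne, Casselman and Clozel \cite{De,Ca,Cl}. We recall a proof which does not use the Weyl integration formula.

\begin{lem}\label{cas}
Let $P=LN$ run through the standard parabolic subgroups.

$a)$ The sets of conjugates of $L_c^\nu$, for $\nu\in\Lambda_L\cap(\fa_G-\fa_P^+)$, form a partition of $G$ into open sets. An invariant distribution supported on one of them has the form $f\mapsto D(f^P)$, where $D$ is $L$-invariant and supported on $L^\nu_c$.

$b)$ For $\pi\in R(G)$ and $\mu\in\Lambda_G$,
\[
\chi_\pi(1_{G^\mu}f)=\sum_P\ \sum_{\nu\in\Lambda_L\cap(\mu-\fa_P^+)}\chi_{r_P\pi}(1_{L_c^\nu}f^P).
\]
\end{lem}

\begin{proof}
$a)$ An element $g$ determines the parabolic subgroups contracted by $g$ and by $g^{-1}$ \cite{De}. Hence the sets form a partition and the maps $G\times^LL^\nu_c\to G$ are injective. They are \'etale, since $1-\mathrm{Ad}(m)$ is invertible on $\mathfrak g/\mathfrak l$ for $m\in L^\nu_c$. So they are open embeddings, and the second assertion is Frobenius descent.

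$b)$ Let $m\in L^\nu_c$. It translates some point $x$ of the building of $L$ by the projection of $\nu$. The groups $K=U_x^{(n)}$ are arbitrarily small and have Iwahori decompositions $K_NK_LK_{\bar N}$. Here $m$ normalizes $K_L$, while $mK_Nm^{-1}\subset K_N$ and $m^{-1}K_{\bar N}m\subset K_{\bar N}$.

The conjugation map $K\times^{K_L}mK_L\to KmK$ has Jacobian $\delta_P(m)^{-1}=|KmK/K|$, so it is bijective. Write $e_K$ for the Haar measure of $K$ of mass $1$. By $a)$ it is enough to test the formula on the measures $e_Kme_K$, and there it reads
\[
\chi_\pi(e_Kme_K)=\delta_P(m)^{1/2}\chi_{r_P\pi}(me_{K_L}).
\]
This holds by Jacquet's lemma. Indeed $\pi^K\to(\pi_N)^{K_L}$ is onto, it carries $e_Kme_K$ to $m$, and $e_Kme_K$ is nilpotent on its kernel.
\end{proof}

\section{The spectral decomposition of compact traces}

We use the lattice point valuation of Lawrence and Khovanskii--Pukhlikov, see \cite[\S3]{BP}. It attaches to a rational polyhedron $Z\subset\fa_M$, not necessarily closed, a rational function $S(Z)$ on $X(M)$. This function is linear in the characteristic function of $Z$. It equals $\sum_{\lambda\in Z\cap\Lambda_M}\chi(\lambda)$ where this sum converges absolutely, and it vanishes if $Z$ is invariant under translations along a line.

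For $Q\in\cP(M)$ let $C_Q\subset\fa_M^G$ be the closed cone on which $\xi_R\geq0$ for all $R\supset Q$. For $\tau\in R(M)$, $\pi\in R(G)$ and rational $\mu\in\fa_G$ we define a rational function of $\chi\in X(M)$ by the finite sum
\begin{equation}\label{rho}
\rho_\pi^\mu(\tau\chi)=\sum_{Q\in\cP(M)}\ \sum_{\psi\in X(M)}[\tau\psi,r_Q\pi]\;S(\mu+C_Q)(\chi\psi^{-1}).
\end{equation}
It is zero if $\mu\notin\Lambda_G$. We write $C^L_{Q'}$ and $\rho^{L,\nu}$ for the same objects for a Levi subgroup $L\supset M$.

\begin{prop}\label{ctr}
Let $\pi\in R(G)$. For $\tau\in R_{st}(M)$ the function $\rho^\mu_\pi(\tau\chi)$ has no poles on $X_u(M)$, and
\[
\chi_\pi(1_{G_c^\mu}f)=\sum_{M\in\cL}\frac{|W^M|}{|W^G|}\int_M\rho^\mu_\pi(\tau)\,\chi_{i_M\tau^*}(f)\,d\tau .
\]
\end{prop}

\begin{proof}
We may assume the statement for all proper Levi subgroups. By Lemma \ref{st} $a)$ there are two cases.

Suppose first that $\pi=i_P\pi'$ with $P=LN\ne G$. An element $mu\in LN$ lies in $G^\mu_c$ if and only if $m\in L_c^\mu$. So the left side is $\chi_{\pi'}(1_{L_c^\mu}f^P)$.

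For $M\subset L$ and a parabolic subgroup $Q'$ of $L$ with Levi factor $M$ we have
\begin{equation}\label{brion}
\sum_{Q:\ Q\cap L=Q'}S(\mu+C_Q)=S(\mu+C_{Q'}^L).
\end{equation}
Indeed, the chambers dual to these cones $C_Q$ subdivide the cone dual to $C^L_{Q'}$ in $(\fa_M^G)^*$. Duality preserves linear relations between characteristic functions of closed cones \cite[\S2]{BP}, and the dual of a cone of smaller dimension contains a line.

The geometric lemma, Claim \ref{known} $a)$ and \eqref{brion} give
\[
\rho_\pi^\mu(\tau\chi)=\sum_{w\in W^G/W^L,\ wL\supset M}\rho^{wL,\mu}_{w\pi'}(\tau\chi).
\]
So the statement for $\pi$ follows from the statement for $\pi'$.

Suppose now that $\pi$ is an unramified twist of an element of $R_{st}(G)_\theta$. By the definition of dual bases and Fourier inversion on $X_u(G)$, the term $M=G$ on the right side is $\chi_\pi(1_{G^\mu}f)$. By Lemma \ref{cas} $b)$,
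\[
\chi_\pi(1_{G^\mu_c}f)-\chi_\pi(1_{G^\mu}f)=-\sum_{P\ne G}\ \sum_{\nu\in\Lambda_L\cap(\mu-\fa_P^+)}\chi_{r_P\pi}(1_{L_c^\nu}f^P).
\]
Apply the induction hypothesis to each term. Replace the sum over standard $P$ by the sum over all $P\supset M_0$ with weights $|W^L|/|W^G|$. For $M\neq G$ the coefficient of $\frac{|W^M|}{|W^G|}\chi_{i_M\tau^*}(f)$ becomes
\begin{equation}\label{series}
-\sum_{P\supset M,\ P\neq G}\ \sum_{\nu\in\Lambda_L\cap(\mu-\fa_P^+)}\rho^{L,\nu}_{r_P\pi}(\tau).
\end{equation}

Let $\pi'$ be irreducible and let $\tau$ have a central character. Then \eqref{rho} gives
\[
\rho_{\pi'}^{L,\nu+H_L(a)}(\tau)=\omega_\tau(a)\,\omega_{\pi'}(a)\,\rho^{L,\nu}_{\pi'}(\tau),\qquad a\in A_L .
\]
By Lemma \ref{st} $b)$, the series \eqref{series} for $\tau\chi$ is therefore a finite sum of geometric series which converge uniformly for $\chi$ near $X_u(M)$. This justifies the interchange of sum and integral, and shows that the sum has no poles on $X_u(M)$. As a rational function the sum is
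\[
-\sum_{Q\in\cP(M)}\sum_\psi[\tau\psi,r_Q\pi]\sum_{P\supset Q,\ P\ne G}S(\mu-\fa_P^++C^L_{Q\cap L})(\chi\psi^{-1}).
\]
The sets $-\fa_P^++C^L_{Q\cap L}$, for $P\supset Q$, form a partition of $\fa_M^G$. This is Langlands' lemma; the sets are the preimages of the faces of $-\overline{\fa_Q^+}$ under the nearest point projection. Since $S(\mu+\fa_M^G)=0$, the inner sum is $-S(\mu+C_Q)$. So \eqref{series} equals $\rho^\mu_\pi(\tau)$.
\end{proof}

\section{Modules attached to a fan}

In this section and the next, $\fa$ is an oriented real vector space of dimension $r>0$ with a lattice $\Lambda$, and $\Sigma$ is the normal fan in $\fa^*$ of a rational simple polytope $\Pi\subset\fa$. We denote cones of $\Sigma$ by $\sigma$, maximal cones (chambers) by $Q$, and fixed rational generators of the rays by $\xi$. Let $\Pi_\sigma$ be the face of $\Pi$ dual to $\sigma$ and $\Vol((h_\xi)_\xi)$ the volume polynomial. Determinants are taken with respect to $\Lambda$.

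For $\lambda\in\Lambda\otimes\Q$ let $e^\lambda$ be the function $s\mapsto e^{\la s,\lambda\ra}$ on $\fa^*_\C$. A \emph{binomial} is a function $e^\lambda-c$ with $\lambda\neq0$ and $c\in\C^\times$. We use the following rings.
\begin{itemize}
\item $\cA^0_\sigma$ is the span of the $e^\lambda$ with $\lambda\perp\sigma$, with all its binomials inverted.
\item $\cA_\sigma$ is generated over $\cA_\sigma^0$ by the $e^\lambda$ with $\lambda\le0$ on $\sigma$. We put $\cA=\cA_{\{0\}}$.
\end{itemize}
For a ray $\xi$ let $\cI_\xi\subset\cA_\xi$ be the ideal generated by the $e^\lambda$ with $\la\xi,\lambda\ra<0$. Note that $\partial_\xi\cA_\xi\subset\cI_\xi$. Let $\cI$ be the subspace $\sum_\xi\cI_\xi$ of $\cA$.

\begin{dfn}
A \emph{$\Sigma$-module} is an $\cA$-module $V$ together with finite-dimensional complex subspaces $V_Q$, one for each chamber, such that $V=V_Q\otimes\cA$ and $\cA^0_\sigma V_Q=\cA_\sigma^0V_{Q'}$ for $\sigma=Q\cap Q'$.
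\end{dfn}

A \emph{connection} on $V$ is a family of operators $\nabla_\eta$, linear in $\eta\in\fa^*$, with $\nabla_\eta(av)=(\partial_\eta a)v+a\nabla_\eta v$. Let $\nabla^Q$ be the connection which kills $V_Q$. For $\eta\in Q\cap Q'$ we have $\nabla_\eta^Q=\nabla_\eta^{Q'}$. So a $\Sigma$-module has a well-defined operator $\nabla_\xi$ for each ray, and the operators attached to the rays of one cone commute. The variables of each monomial of $\Vol$ belong to one cone. Hence $\cM=\Vol((\nabla_\xi)_\xi)$ is well defined.

The difference of two connections lies in $\End_\cA(V)\otimes\fa$. We identify $\bigwedge^r\fa$ with $\R$ and put
\[
c(\nabla^0,\dots,\nabla^r)=\frac1{r!}(\nabla^1-\nabla^0)\wedge\dots\wedge(\nabla^r-\nabla^{r-1})\in\End_\cA(V).
\]
This is a cocycle on the complex of ordered tuples of connections, because it is a cup product of $1$-cocycles.

Let $Y$ be an oriented polytope of dimension $r$. Take a triangulation of $Y$ with ordered vertices and a connection $\nabla^p$ for each vertex $p$. We denote by $c(Y,\nabla^\bullet)$ the sum $\sum\pm c(\nabla^{p_0},\dots,\nabla^{p_r})$ over the $r$-simplices, with signs given by the orientation. Suppose that every face $Y'$ of $Y$ carries a non-empty set $\cC(Y')$ of connections, increasing with $Y'$. We call $\nabla^\bullet$ \emph{subordinate} to $\cC$ if $\nabla^p\in\cC(Y')$ whenever $p\in Y'$.

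\begin{lem}\label{carrier}
For two triangulations with subordinate families, the difference of the sums $c(Y,\nabla^\bullet)$ is an integral combination of values of $c$ on tuples, each of which lies in $\cC(Y')$ for a proper face $Y'$.
\end{lem}

\begin{proof}
Each family defines an augmentation preserving map from the cellular chain complex of $Y$ to the complex of tuples. It sends $Y'$ into the acyclic complex of tuples in $\cC(Y')$. By the acyclic carrier theorem the two maps are related by a homotopy $k$ with the same property. As $c$ is a cocycle, the difference is $c(k\,\partial Y)$.
\end{proof}

Let $\cC_0(\Pi_\sigma)$ be the set of connections which agree with $\nabla_\xi$ in the direction of each ray $\xi$ of $\sigma$. Choose a chamber $Q(\sigma)\supset\sigma$ for every cone.

\begin{lem}\label{vol}
We have
\begin{equation}\label{flag}
\cM=\frac1{r!}\sum_{(\xi_1,\dots,\xi_r)}\frac1{|\det(\xi_1,\dots,\xi_r)|}\prod_{i=1}^r\bigl(\nabla^{Q(\sigma_i)}_{\xi_i}-\nabla^{Q(\sigma_{i-1})}_{\xi_i}\bigr).
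\end{equation}
Here the sum is over all sequences of rays which span a chamber, and $\sigma_i$ is spanned by $\xi_1,\dots,\xi_i$. In particular $\cM$ is $\cA$-linear. Moreover $\cM=c(\Pi,\nabla^\bullet)$ for every family subordinate to $\cC_0$.
\end{lem}

\begin{proof}
Let $\Vol_\sigma$ be the derivative of $\Vol$ taken once in each variable $h_\xi$ with $\xi\in\sigma$, and put $\Vol_{\sigma,\xi}=\partial\Vol_\sigma/\partial h_\xi$. Translation invariance of volume gives $\sum_\xi\Vol_{\sigma,\xi}\cdot\xi=0$. Together with Euler's identity this yields
\[
(r-\dim\sigma)\Vol_\sigma(\nabla)=\sum_\xi\bigl(\nabla_\xi-\nabla_\xi^{Q(\sigma)}\bigr)\Vol_{\sigma,\xi}(\nabla).
\]
A term can be non-zero only if $\xi\notin\sigma$ and $\sigma,\xi$ span a cone of $\Sigma$. For a chamber, $\Vol_Q=|\det(\xi_1,\dots,\xi_r)|^{-1}$. Iteration gives \eqref{flag}.

The form $\nabla^{Q(\sigma_i)}-\nabla^{Q(\sigma_{i-1})}$ vanishes on $\xi_1,\dots,\xi_{i-1}$. So \eqref{flag} is $c(\Pi,\nabla^\bullet)$ for the barycentric subdivision, with $\nabla^{Q(\sigma)}$ at the barycenter of $\Pi_\sigma$. Differences of connections in $\cC_0(\Pi_\xi)$ vanish on $\xi$, so $c$ vanishes on $\cC_0(\Pi_\xi)$. Now apply Lemma \ref{carrier}.
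\end{proof}

For rational $\eta\in\fa^*$ we define a non-archimedean absolute value on the fraction field of $\cA$ by $|\sum a_\lambda e^\lambda|_\eta=\max\{e^{\la\eta,\lambda\ra}:a_\lambda\ne0\}$. It satisfies $|\partial_\zeta a|_\eta\le|a|_\eta$ for all $\zeta\in\fa^*$. We call $a\in\cA$ \emph{bounded} if $|a|_\eta\le1$ for all $\eta$.

\begin{lem}\label{bound}
The function $\tr\cM$ is bounded.
\end{lem}

\begin{proof}
Fix $\eta$. All the data are defined over the field generated by the $e^\lambda$ with $\lambda$ in some lattice. We work over this field, on which $|\ |_\eta$ is discrete or trivial. Let $N_Q$ be the ultrametric norm on $V$ for which a basis of $V_Q$ is orthonormal. The operators $\nabla^Q_\zeta$ do not increase $N_Q$.

Choose a continuous partition of unity $(w_Q)$ on $\Pi$ such that $w_Q$ vanishes on $\Pi_\sigma$ unless $Q\supset\sigma$. For $p\in\Pi$ put $N_p=\max_Qw_Q(p)N_Q$. These are ultrametric norms equivalent to the $N_Q$, and they depend uniformly continuously on $p$.

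Let $p$ lie in the relative interior of $\Pi_\sigma$. The operators $\nabla_\xi$ with $\xi\in\sigma$ do not increase $N_p$. Since the absolute value is discrete or trivial, $N_p$ has an orthogonal basis. The connection which kills this basis does not increase $N_p$ either. Use the first operators on the span of $\sigma$ and the second ones on a complement. This gives a connection $\nabla^p\in\cC_0(\Pi_\sigma)$ which does not increase $N_p$.

Given $\varepsilon>0$, take a triangulation so fine that $N_p\le(1+\varepsilon)N_{p'}$ whenever $p,p'$ lie in one simplex. On a simplex $(p_0,\dots,p_r)$ the differences of the connections have norm at most $(1+\varepsilon)^2$ with respect to $N_{p_0}$. So $|\tr c(\nabla^{p_0},\dots,\nabla^{p_r})|_\eta\le(1+\varepsilon)^{2r}$. By Lemma \ref{vol} and the ultrametric inequality the same bound holds for $\tr\cM$. Let $\varepsilon\to0$.
\end{proof}

\section{An index formula}

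\begin{lem}\label{uniq}
A bounded element of $\cI$ is zero.
\end{lem}

\begin{proof}
Let $a=\sum a_\xi$ be bounded, with $a_\xi\in\cI_\xi$. Fix $\lambda\in\Lambda\otimes\Q$. For $\nu\in\fa^*$ outside finitely many hyperplanes, none of the denominators vanishes on $\nu+i\fa^*$. Let $m(\nu)$ and $m_\xi(\nu)$ be the mean values of the periodic functions $ae^{-\lambda}$ and $a_\xi e^{-\lambda}$ on this set.

The function $a_\xi$ is a sum of terms $a'e^{\lambda'}$ with $a'\in\cA^0_\xi$ and $\la\xi,\lambda'\ra<0$. Such a term contributes to $m_\xi$ only if $\la\xi,\lambda'-\lambda\ra=0$. Hence $m_\xi$ is invariant under translations by $\R\xi$, and it vanishes unless $\xi$ belongs to $T=\{\xi:\la\xi,\lambda\ra<0\}$. For $T'\subset T$ put $\eta_{T'}=-\sum_{\xi\in T'}\xi$. We obtain, for large $t$,
\[
\sum_{T'\subset T}(-1)^{|T'|}\,m(\nu+t\eta_{T'})=0 .
\]
For large $t$ each binomial $b$ in the denominator of $a$ has modulus at least a constant times $|b|_\eta^t$ on $\nu+t\eta+i\fa^*$. As $|a|_\eta\le1$, the function $a$ stays bounded on these sets. For $T'\neq\emptyset$ we have $\la\eta_{T'},\lambda\ra>0$, so the corresponding term tends to $0$. Thus $m(\nu)=0$. Since $\lambda$ is arbitrary, $a=0$.
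\end{proof}

Let $Q$ be a chamber with rays $\xi_1,\dots,\xi_r$. By \emph{coordinates for $Q$} we mean functions $u_i=e^{-\beta_i}$, where the $\beta_i$ are rational, $\la\xi_i,\beta_i\ra>0$, and $\la\xi_j,\beta_i\ra=0$ for $j\ne i$. Then $\C[u]\subset\cA_Q$.

We call a bounded complex $L$ of free $\C[u]$-modules of finite rank \emph{good} if its homology is finite-dimensional and the $u_i$ act on it invertibly. For $z\in(\C^\times)^r$ let $\eu_z(L)$ be the Euler characteristic of the part of the homology supported at $u=z$. We put
\[
\operatorname{Ind}(L)=|\det(\beta_1,\dots,\beta_r)|\sum_z\eu_z(L)\prod_{i=1}^r\frac{u_i/z_i}{1-u_i/z_i}.
\]
We write $\str$ for the alternating sum of the traces on the terms of a complex.

\begin{prop}\label{index}
Let $K$ be a bounded complex of $\cA$-modules whose terms are $\Sigma$-modules. Suppose that each chamber $Q$ has coordinates $u$ for which $L_Q=K_Q\otimes\C[u]$ is a good subcomplex of $K$. Then
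\[
\str(\cM\mid K)=\sum_Q\operatorname{Ind}(L_Q).
\]
\end{prop}

\begin{proof}
Both sides are bounded, the left one by Lemma \ref{bound}. By Lemma \ref{uniq} it is enough to prove the equality modulo $\cI$. All connections below preserve the grading, and $d$ is the differential.

\emph{Step 1: separation of the chambers.} The complex $K_\sigma=\cA_\sigma L_Q$ does not depend on $Q\supset\sigma$. Call a connection \emph{$\sigma$-regular} if it preserves $K_\sigma$ and its component along each ray $\xi$ of $\sigma$ maps $K_\sigma$ into $\cI_\xi K_\xi$. Such a connection is regular for all faces of $\sigma$, and $\nabla^Q$ is $Q$-regular. On a tuple of $\xi$-regular connections $\str c$ lies in $\cI_\xi$. To see this, evaluate the wedge product on a basis which contains $\xi$.

Let $\sigma$ be a proper face of $Q$. Then some $\beta_i$ is orthogonal to $\sigma$. A non-zero polynomial in $u_i$ kills the homology of $L_Q$, and it is invertible in $\cA_\sigma$. So $K_\sigma$ has a contracting homotopy $k$. The formula
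\[
\tilde\nabla^\sigma=d\,\nabla^Qk+\nabla^Qk\,d
\]
defines a $\sigma$-regular connection which commutes with $d$. For a chamber put $\tilde\nabla^Q=\nabla^Q$. Place $\tilde\nabla^\sigma$ at the barycenter of $\Pi_\sigma$. Apply Lemma \ref{carrier} to the sets of regular connections, and use Lemma \ref{vol}. We get
\[
\str\cM\equiv\str c(\Pi,\tilde\nabla^\bullet)=\sum_Q\str c(\square_Q,\tilde\nabla^\bullet)\pmod\cI ,
\]
where $\square_Q$ is the union of the barycentric simplices which contain the vertex $\Pi_Q$.

\emph{Step 2: each term is an additive invariant.} The set $\square_Q$ is combinatorially a cube. Its vertices are the faces $\sigma$ of $Q$, and its faces are the intervals $[\sigma',\sigma'']$. Let $L$ be any good complex. Attach to $[\sigma',\sigma'']$ the set of $\sigma'$-regular connections on $L\otimes\cA$ which, if $\sigma''\ne Q$, commute with $d$. Subordinate families exist by Step 1.

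On a proper face we have $\sigma'\neq\{0\}$ or $\sigma''\ne Q$. In the first case $\str c\in\cI$. In the second case $c$ is an endomorphism of the contractible complex $L\otimes\cA$, so $\str c=0$. By Lemma \ref{carrier} the class
\[
\omega(L)=\str c(\square_Q,\nabla^\bullet)\in\cA/\cI
\]
does not depend on the subordinate family. It remains to show that $\omega(L)\equiv\operatorname{Ind}(L)$.

If $L$ is acyclic, then all the connections can be chosen to commute with $d$, so $\omega(L)=0$. Given a short exact sequence $0\to L'\to L\to L''\to0$ of good complexes, we can choose a basis of $L$ and homotopies $k$ compatible with $L'$. Then all the connections preserve $L'\otimes\cA$, and $\omega(L)=\omega(L')+\omega(L'')$. So $\omega$ is invariant under quasi-isomorphisms and additive in distinguished triangles, and the same is true of $\operatorname{Ind}$. Every finite-dimensional $\C[u]$-module has a finite free resolution. Hence we may assume that $L$ is the Koszul resolution of a point $z$.

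\emph{Step 3: the Koszul complex.} Now $L$ is the exterior algebra on $\varepsilon_1,\dots,\varepsilon_r$, with $d\varepsilon_i=y_i=1-u_i/z_i$. For a face $\sigma$ of $Q$ let $J_\sigma=\{i:\xi_i\notin\sigma\}$. The $y_i$ with $i\in J_\sigma$ are invertible in $\cA_\sigma$. Let $\nabla^Q$ kill the standard basis. For $\sigma\ne Q$ choose $i\in J_\sigma$, and let $\nabla^\sigma$ be the connection which acts by derivations of the exterior algebra and satisfies
\[
\nabla^\sigma_\eta\varepsilon_j=\frac{\partial_\eta y_j}{y_j}\,\varepsilon_j\quad(j\in J_\sigma),\qquad
\nabla^\sigma_\eta\varepsilon_j=\frac{\partial_\eta y_j}{y_i}\,\varepsilon_i\quad(j\notin J_\sigma).
\]
It is $\sigma$-regular and commutes with $d$.

On one simplex of $\square_Q$ the sets $J_\sigma$ form a chain. So the connections at its vertices are simultaneously triangular, and only their diagonal parts contribute to the trace. Put $t_j=(u_j/z_j)/(1-u_j/z_j)$. The diagonal entry of $\nabla^\sigma$ at $\varepsilon_J=\bigwedge_{j\in J}\varepsilon_j$ is
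\[
p_\sigma=\sum_{j\in J\cap J_\sigma}t_j\beta_j\in\cA\otimes\fa .
\]
For a module of rank one, $c(\square_Q,\nabla^\bullet)$ is the signed volume of the parallelepiped with vertices $p_\sigma$. The edges of $\Pi$ leave the vertex $\Pi_Q$ in the directions $-\beta_j$. So this volume is $|\det(\beta_j)|\prod_j(-t_j)$ if $J=\{1,\dots,r\}$, and it is zero otherwise. Taking into account the sign $(-1)^{|J|}$, we get $\omega(L)\equiv|\det(\beta_j)|\prod_jt_j=\operatorname{Ind}(L)$.
\end{proof}

For $r=0$ the proposition says that a complex and its homology have the same Euler characteristic. We use it in this case too.

\section{Induced representations and the building}

We return to the notation of the Introduction, with $\tau$ irreducible. Let $\Sigma$ be the fan in $\fa^*$ whose chambers correspond to the $Q\in\cP(M)$ and whose rays are spanned by the $\xi_R$. It is simplicial, and it is the normal fan of a zonotope.

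Define $h_Q(\kappa)\in\fa$ by $\la\xi_R,h_Q(\kappa)\ra=b_R(\kappa)$ for all $R\supset Q$. These vectors are rational. They all lie in one lattice, because $Q$ has finitely many orbits on the facets. Let $V_{Q,\kappa}$ be the space of the families
\[
\varphi(s,g)=e^{\la s,h_Q(g\kappa)\ra}\varphi(g),\qquad\varphi\in i_Q(\tau)^{U_\kappa}.
\]
They trivialize the bundle of the spaces $i_Q(\tau_s)^{U_\kappa}$, and they are killed by $\nabla_R$ for $R\supset Q$. We have $gV_{Q,\kappa}=V_{Q,g\kappa}$.

\begin{lem}\label{fan}
The subspaces $J_{Q|P}^{-1}V_{Q,\kappa}$ make $V_\kappa=V_{P,\kappa}\otimes\cA$ a $\Sigma$-module. Its operators $\nabla_\xi$ are the $\nabla_R$, and its operator $\cM$ is $\cM_\kappa$. Moreover $\cM_{g\kappa}=g\cM_\kappa g^{-1}$.
\end{lem}

\begin{proof}
By \cite[IV.1, IV.3]{W} the operators $J_{Q'|Q}$ are rational, generically invertible, and multiplicative along minimal galleries. So for adjacent $Q,Q'$ the transition map is $J_{Q'|Q}$ or $J_{Q|Q'}^{-1}$.

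Let $R$ contain both $Q$ and $Q'$. In its domain of convergence $J_{Q'|Q}$ is an integral over left translations by a unipotent subgroup of $R$. These translations preserve $b_R$. So $J_{Q'|Q}$ commutes with $\nabla_R$. Its matrix in bases of $V_{Q,\kappa}$ and $V_{Q',\kappa}$ is therefore constant along the wall $Q\cap Q'$. Hence its entries are rational functions of a single exponential, and they lie in the field $\cA^0_{Q\cap Q'}$. Any two chambers containing a cone $\sigma$ are joined by a gallery of chambers containing $\sigma$. This proves the first assertion, and the others follow from the definitions.
\end{proof}

We recall from \cite[I.2]{ScSt} that $U_\kappa$ is a compact open normal subgroup of $G_\kappa$, and that $U_{\kappa'}\subset U_\kappa$ for $\kappa'\subset\bar\kappa$. We write $U_x=U_\kappa$ for $x\in\kappa$. For $x$ in the standard apartment, $U_x$ is the product of a subgroup of $M_0$ independent of $x$ and of its intersections with the root subgroups. The filtration subgroup for a root $\alpha$ is given by the strict inequality $\val>n-\alpha(x)$. So it does not change when $\alpha(x)$ decreases slightly. The stabilizer of $x$ in the same root subgroup is given by $\val\ge-\alpha(x)$, and does not change when $\alpha(x)$ increases slightly.

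For a closed subcomplex $Y\subset\cB$ and a smooth representation $\pi$ we have the chain complex
\[
C(Y,\pi)=\bigoplus_{\kappa\subset Y}\pi^{U_\kappa}\otimes\ori_\kappa ,
\]
where $\ori_\kappa$ is the orientation line. If $\pi$ is spanned by the $\pi^{U_x}$, then $C(\cB,\pi)$ is a resolution of $\pi$ by projective $G^0$-modules (\cite[II.3.1]{ScSt}, \cite[Theorem 2.4]{MS}).

Fix $Q=MN\in\cP(M)$. For $\lambda\in\fa$ let $Y_\lambda$ be the union of the facets $\kappa$ with $b_R(\kappa)\ge\la\xi_R,\lambda\ra$ for all $R\supset Q$. It is the largest closed subcomplex of an intersection of horoballs, and it is stable under $M^0N$.

\begin{lem}\label{horo}
Let $\pi$ be admissible. The complex of coinvariants $\bigl(C(\cB,\pi)/C(Y_\lambda,\pi)\bigr)_N$ is contractible as a complex of $M^0$-modules.
\end{lem}

\begin{proof}
We may assume that $r>0$. Let $\cB_M$ be the union of the $M$-translates of the standard apartment. Every $N$-orbit of facets contains exactly one facet $\kappa\subset\cB_M$. Let $N_\kappa$ be its stabilizer in $N$. Our complex is
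\[
\bigoplus_{\kappa\subset\cB_M,\ \kappa\not\subset Y_\lambda}W_\kappa\otimes\ori_\kappa,\qquad W_\kappa=(\pi^{U_\kappa})_{N_\kappa}\simeq\pi^{U_\kappa N_\kappa}.
\]
It is a bounded complex of projective $M^0$-modules, so it is enough to prove that it is acyclic.

Choose $v\in\fa_Q^+$. Translation by $\R v$ is a flow on $\cB_M$, and we can write $\cB_M=Z\times\R v$. Let $x\in\kappa\subset\cB_M$, and let $\kappa^+$ be the facet which contains $x+\varepsilon v$ for small $\varepsilon>0$. We claim:

(i) the map $W_{\kappa^+}\to W_\kappa$ is an isomorphism;

(ii) $b_R(\kappa^+)=b_R(\kappa)$ for all $R\supset Q$.

To prove this we may assume that $x$ lies in the standard apartment. Along the flow the roots in $N$ increase, those in $M$ are constant, and those in $\bar N$ decrease. So the groups $N_\kappa$, $U_\kappa\cap M$ and $U_\kappa\cap\bar N$ are the same for $\kappa$ and $\kappa^+$. Their product is $U_\kappa N_\kappa$, which proves (i).

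For (ii), choose a minimal parabolic subgroup of $Q$ containing $M_0$ and a regular dominant vector $v_0$ for it. Let $C$ be the closed alcove which contains $x+\varepsilon v+\varepsilon^2v_0$. It contains $\overline{\kappa^+}$. Let $\Gamma$ be the finite group generated by the reflections in the walls through $\kappa$. The star $\Gamma C$ is convex and meets the affine span of $\kappa$ in $\bar\kappa$. So for $y\in C$ the average $y'$ of the orbit $\Gamma y$ lies in $\bar\kappa$. Since $C$ lies in the dominant chamber of $\Gamma$, the vector $y-y'$ is a non-negative combination of positive coroots. Hence $b_R(y)\ge b_R(y')$, which proves (ii).

The dual of our complex computes $H^*(\cB_M,\cG)$, where $\cG$ is the cellular sheaf with stalk $W_\kappa^*$ on a facet $\kappa\not\subset Y_\lambda$ and with stalk $0$ on $Y_\lambda$. We have $\la\xi_R,v\ra>0$ for $R\supset Q$, and $Y_\lambda$ contains all points at which these $b_R$ are large. So the projection of $T_j=Z\times[-j,\infty)v$ to $Z$ is proper on the support of $\cG$.

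By (i) and (ii), each fiber of this projection consists of finitely many intervals $[t,t')$ on which $\cG$ is constant, followed by a half-line on which $\cG=0$. A constant sheaf on $[t,t')$, extended by zero, has no cohomology. By proper base change $H^*(T_j,\cG)=0$ for all $j$. The interiors of the $T_j$ exhaust $\cB_M$, so $H^*(\cB_M,\cG)=0$.
\end{proof}

\begin{prop}\label{trace}
For $\pi\in R(G)$ and $\mu\in\Lambda_G$ we have $\chi_\pi(E_\tau^\mu(s))=\rho^\mu_\pi(\tau_s)$.
\end{prop}

\begin{proof}
We may assume that $\pi$ is irreducible. Consider the complex
\[
K=\Bigl(\bigoplus_{\kappa\subset\cB}V_\kappa\otimes\ori_\kappa\otimes\pi\Bigr)_{G^0}
\]
with the differential of $C(\cB,V_s)$. By Lemma \ref{fan} its terms are $\Sigma$-modules, with $K_Q$ formed from the spaces $V_{Q,\kappa}$. The group $\Lambda_G=G/G^0$ acts on $K$ and preserves each $K_Q$. The action is semisimple, since $A_G$ acts by a character. The summand of an orbit $G^0\kappa$ is stable under $\mu$ exactly when $G_\kappa\cap G^\mu\ne\emptyset$. Therefore \eqref{E} gives
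\begin{equation}\label{lef}
\chi_\pi(E^\mu_\tau(s))=(-1)^r\str(\mu\,\cM\mid K).
\end{equation}

We check the hypothesis of Proposition \ref{index}. Fix $Q=MN$. Choose coordinates $u_i=e^{-\beta_i}$ for $Q$ such that the lattice $\Lambda'=\bigoplus\Z\beta_i$ contains all $h_Q(\kappa)$. It then contains the projection of $\Lambda_M$ to $\fa$. Let $\mathbb I=i_Q(\tau\otimes\C[\Lambda'])$, where $M$ acts on $\C[\Lambda']$ through this projection. Write elements of $\mathbb I$ as $\varphi=\sum_{\lambda\in\Lambda'}\varphi_\lambda e^\lambda$. Then $V_{Q,\kappa}\otimes\C[u^{\pm1}]=\mathbb I^{U_\kappa}$ and
\[
V_{Q,\kappa}\otimes\C[u]=\{\varphi\in\mathbb I^{U_\kappa}:\ \varphi_\lambda(g)=0\text{ unless }g\kappa\subset Y_\lambda\}.
\]
Since $Y_\lambda$ is closed, $L_Q=K_Q\otimes\C[u]$ is a subcomplex.

As a $G^0$-module, $\mathbb I$ is the direct sum of copies of the compactly induced module $\ind_{M^0N}^{G^0}\tau$. They are given by the components $\varphi_\lambda$, with $\lambda$ in a set of representatives of $\Lambda'/\Lambda$. After taking coinvariants we may impose the $U_\kappa$-invariance on $\pi$ instead of on $\mathbb I$, and this respects the differentials and the support conditions. So Shapiro's lemma identifies the inclusion $L_Q\subset L_Q[u^{-1}]$ with
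\[
\bigoplus_{\lambda\in\Lambda'/\Lambda}\bigl(\tau\otimes C(Y_\lambda,\pi)\bigr)_{M^0N}\ \subset\ \bigoplus_{\lambda\in\Lambda'/\Lambda}\bigl(\tau\otimes C(\cB,\pi)\bigr)_{M^0N}.
\]
By Lemma \ref{horo} it is a quasi-isomorphism.

By the choice of $n$ the complex $C(\cB,\mathbb I)$ resolves $\mathbb I$. So Frobenius reciprocity gives
\[
H_*(L_Q)=H_*(G^0,\mathbb I\otimes\pi)=\bigl(\C[\Lambda']\otimes H_*(M^0,\tau\otimes r_Q\pi)\bigr)_\Lambda ,
\]
compatibly with the actions of $\C[u]$ and of $\Lambda_M/\Lambda=\Lambda_G$. In particular $L_Q$ is good.

We now apply Proposition \ref{index} to each eigenspace of $\Lambda_G$ in $K$. The generalized $\psi^{-1}$-eigenspace of $\Lambda_M$ in $H_*(M^0,\tau\otimes r_Q\pi)$ has Euler characteristic $[\tau\psi,r_Q\pi]$. It contributes this number at each character $z$ of $\Lambda'$ with $z|_\Lambda=\psi|_\Lambda$. Choose a lift $\mu+\lambda_0\in\Lambda_M$ of $\mu$, with $\lambda_0\in\Lambda'$. Then $\mu$ acts on this contribution with the eigenvalue $z(\lambda_0)\psi(\mu+\lambda_0)^{-1}$.

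Let $C_Q^\circ$ be the interior of $C_Q$. Since $|\det(\beta_i)|=[\Lambda':\Lambda]^{-1}$, the coefficient of $[\tau\psi,r_Q\pi]$ in $\str(\mu\cM\mid K)$ is the rational function defined by the series
\[
\frac1{[\Lambda':\Lambda]}\sum_z\frac{z(\lambda_0)}{\psi(\mu+\lambda_0)}\sum_{\lambda\in\Lambda'\cap(-C_Q^\circ)}\frac{e^{\la s,\lambda\ra}}{z(\lambda)}
=\sum_{\lambda\in(\lambda_0+\Lambda)\cap(-C_Q^\circ)}\frac{e^{\la s,\lambda\ra}}{\psi(\mu+\lambda)} .
\]
This is $S(\mu-C^\circ_Q)(e^s\psi^{-1})$. Finally $(-1)^rS(\mu-C_Q^\circ)=S(\mu+C_Q)$. Indeed, the characteristic function of $C_Q$ is $\prod_{R\supset Q}(1-1_{\xi_R<0})$, and all terms of the expansion but one are invariant along a line. Now compare \eqref{lef} with \eqref{rho}.
\end{proof}

\begin{rem}\label{norm}
The proof is unchanged if the rank one intertwining operators are multiplied by non-zero rational functions of the corresponding coroots. So one may use normalized operators in \eqref{E}.
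\end{rem}

\section{Proof of Theorems \ref{main} and \ref{orb}}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\tau\in R_{st}(M)$ and $n$. The measures $E^\mu_{\tau\chi}(s)$ lie in a finite-dimensional subspace of $\cH$ which does not depend on $\chi$ and $s$. By Claim \ref{known} $b)$, finitely many characters $\chi_\pi$ form a system of coordinates on its image in $\cH_G$. By Proposition \ref{trace} the coordinates of $E^\mu_{\tau\chi}(s)$ are the functions $\rho_\pi^\mu(\tau\chi e^s)$. They involve no choices, and by Proposition \ref{ctr} they have no poles where $\chi e^s$ is unitary. This proves $a)$.

By Propositions \ref{ctr} and \ref{trace}, every irreducible character takes the same value on the two sides of $b)$. So the two sides are equal by Claim \ref{known} $b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orb}]
The distribution $I_\gamma$ is supported on $G_c^\mu$, where $\mu=H_G(\gamma)$. The class of $\gamma$ is closed and its centralizer is compact modulo $A_G$. So only finitely many facets are stable under $\gamma$.

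Integrate the term $\kappa$ of \eqref{E} over the $G^0$-conjugates of $\gamma$. Since $\cM_{g\kappa}=g\cM_\kappa g^{-1}$, the result is the sum of the corresponding traces over the $\gamma$-stable facets in $G^0\kappa$. The sum over all $\kappa$ does not change when $\gamma$ is replaced by a $G$-conjugate. Hence $I_\gamma(E^\mu_\tau(s))$ is the sum in the theorem. Now apply $I_\gamma$ to Theorem \ref{main} $b)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{meas}]
The support of $D$ meets only finitely many of the open and closed sets of Lemma \ref{cas} $a)$. So $D$ is a finite sum of distributions $f\mapsto D'(f^P)$, with $D'$ supported on some $L_c^\nu$. Apply Theorem \ref{main} to $L$ and $D'$, and decompose the virtual tempered representations $i_M\tau^*$ into irreducible ones. This gives $m$.

To prove uniqueness, let $m$ be a measure on one Bernstein component with $\int\chi_\pi\,dm=0$. The map $p$ which sends a tempered representation to its infinitesimal character has finite fibers and relatively compact image. On the closure of this image the Bernstein center gives an algebra of functions which separates points. It is stable under complex conjugation, because tempered representations are unitary. Replace $f$ by its products with elements of the center and use the Stone--Weierstrass theorem. We get $p_*(\chi_\pi(f)\,m)=0$ for every $f\in\cH$.

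Disintegrate $m$ along $p$. Since $\cH$ has countable dimension, almost every fiber measure gives a linear relation between finitely many irreducible characters. These relations are trivial, so $m=0$.
\end{proof}

\section{The case of $\PGL(2,F)$}

We show how the formula of \cite{K} appears on the unramified component, where we can take $n=0$. Let $q$ be the order of the residue field and $M$ the diagonal torus. Then $\Lambda=\Z$, the edges of the tree have length $1$, and $\cM_\kappa=\nabla_P+\nabla_{\bar P}$. Let $\tau$ be trivial and put
\[
z=e^{-2s},\qquad p(z)=\frac{1-q^{-2}}{(1-q^{-1}z)(1-q^{-1}z^{-1})}.
\]

For a vertex $x$ the space $V_s^{U_x}$ is the sum of the trivial and the Steinberg representation of the finite group $G_x/U_x$. Up to constants, the normalized intertwining operator acts on them by $1$ and by $(z-q^{-1})/(1-q^{-1}z)$. So, using Remark \ref{norm}, $\cM_x$ acts by $0$ and by $2p(z)$.

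For an edge $\kappa$ with vertex $x$ the space $V_s^{U_\kappa}$ is two-dimensional. Replacing $b_R(gx)$ by $b_R(g\kappa)$ adds $1$ to the trace for each of the two groups $R$. So $\tr\cM_\kappa=2p(z)+2$.

Let $\gamma$ fix $k+1\geq1$ vertices, and therefore $k$ edges. The trace of $\gamma$ on the Steinberg representation at a fixed vertex is the number of fixed edges at this vertex minus $1$. These traces add up to $k-1$. Hence
\[
L_\gamma(\tau_s)=-\bigl(2(k-1)p(z)-k(2p(z)+2)\bigr)=2\bigl(k+p(z)\bigr).
\]
Let $\St$ and $\St'$ be the two unramified twists of the Steinberg representation of $G$. For both of them $L_\gamma=(k-1)-k=-1$. So the unramified component of $I_\gamma$ is
\[
-\chi_{\St}-\chi_{\St'}+\int_{X_u(M)}\bigl(k+p(z)\bigr)\,\chi_{i_M\chi}\,d\chi .
\]

Normalize $dg$ so that $\St$ has formal degree $1$. By \eqref{pl}, the unramified component $\delta_{un}$ of the distribution $f\,dg\mapsto f(1)$ is
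\[
\delta_{un}=\chi_{\St}+\chi_{\St'}+\int_{X_u(M)}\Bigl(\frac{q+1}{q-1}-p(z)\Bigr)\chi_{i_M\chi}\,d\chi .
\]
Thus the unramified component of $I_\gamma$ equals
\[
-\delta_{un}+\Bigl(k+\frac{q+1}{q-1}\Bigr)\int_{X_u(M)}\chi_{i_M\chi}\,d\chi .
\]
The last integral is the unramified component of the regular unipotent orbital integral. This is the expansion of \cite{K}, with its two coefficients computed.

\end{document}
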